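\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Zed}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathcal{C}}
\DeclareMathOperator{\Mod}{Mod}

\begin{document}
\title{Finitely many knots for each finite surgery}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Once $p$ is fixed, only finitely many knots in $S^3$ have an elliptic $p/q$-surgery. In particular, each lens space is surgery on only finitely many knots. The proof combines a count of Scharlemann cycles on the fiber surface with estimates on hyperbolic cusps.
\end{abstract}


\section{Introduction}
Let $S^3_{p/q}(K)$ be the result of $p/q$-surgery on a knot $K\subset S^3$, where always $q\neq0$. The surgery is \emph{finite} if this manifold is elliptic, and we count lens spaces as elliptic. One would like to list both the manifolds and the knots that occur. Doig~\cite{doig} proved that the list of manifolds is finite for each $p$, and that list is now known. We prove that the list of knots is finite too.

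\begin{thm}\label{main}
For each integer $p$, there are only finitely many pairs $(K,q)$, with $K\subset S^3$ a nontrivial knot, such that $S^3_{p/q}(K)$ is elliptic. Moreover, only finitely many knots of any given genus have a finite surgery.
\end{thm}

The difficulty lies with hyperbolic knots. Such a knot with a finite surgery is fibered and satisfies $|p|\geq 2g(K)$, and these two properties are enough.

\begin{thm}\label{general}
Let $Y$ be a closed orientable $3$-manifold with no incompressible torus. Consider the hyperbolic fibered knots $K$ in integer homology spheres, and the slopes $p/q$ with
\[|p|\geq 2g(K),\]
such that $p/q$-surgery on $K$ is homeomorphic to $Y$. The resulting pairs (exterior, slope) fall into finitely many homeomorphism classes.
\end{thm}

The proofs pass to subsequences, and they give no explicit bound on the number of knots.

\paragraph{Background.} Doig's theorem has been sharpened to a classification. Greene determined which lens spaces are knot surgeries~\cite{greenelens}, and Gu~\cite{gu} and Li and Ni~\cite{lini} treated the tetrahedral, octahedral, and icosahedral manifolds. For prism manifolds, Ni and Zhang improved Doig's bound~\cite{nizhang}, and Ballinger, Hsu, Mackey, Ni, Ochse, and Vafaee found the complete list~\cite{prism}. These methods control the knot Floer homology of $K$, but it is not known that this leaves finitely many knots. The expectation that there are finitely many $L$-space knots of each genus goes back to Hedden and Watson~\cite{heddenwatson}, and Baker and Motegi studied it for twist families~\cite{bakermotegi}. Theorem~\ref{main} confirms it for knots with a finite surgery.

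Less is known about the knots themselves. For lens spaces, Theorem~\ref{main} would follow from the Berge conjecture, which is open. Baker proved that conjecture when $p\geq 4g-1$~\cite{baker}, and Schmalian and Sivek proved it when $g\leq5$~\cite{schmaliansivek}; see also Guo~\cite{guo}. Schmalian and Sivek also showed that each genus has finitely many hyperbolic $L$-space knots whose invariant foliations have only even prong numbers, a class which includes the hyperbolic knots with a finite surgery of slope greater than $4g-3$.

The closest result to Theorem~\ref{general} that we know is due to Zung~\cite{zung}: a $3$-manifold is $p/q$-surgery on a hyperbolic fibered knot in $S^3$ in finitely many ways with $q\geq6$ and $p\not\equiv0,\pm1,\pm2 \pmod q$. It does not reach finite surgeries on hyperbolic knots, which have $|q|\leq2$~\cite{boyerzhang}. Some hypothesis on $K$ is needed in Theorem~\ref{general}, since Teragaito~\cite{teragaito}, following Osoinach~\cite{osoinach}, obtained one small Seifert fibered space by surgery on infinitely many hyperbolic knots.

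\paragraph{Outline.} Section~\ref{sectgenus} checks that $|p|\geq2g$ for finite surgeries. Section~\ref{sectplanar} shows that this inequality lets us move disks and annuli off the core of the surgery. Here a \emph{planar} surface is a compact oriented surface whose components have genus zero and nonempty boundary.

\begin{thm}\label{transfer}
Let $N$ be a compact oriented $3$-manifold with a torus boundary component $\partial_0N$. Let $S\subset N$ be a properly embedded, connected, orientable surface of genus $g$ whose boundary is a single essential curve in $\partial_0N$. Let $\alpha$ be a slope on $\partial_0N$ with $\Delta(\alpha,\partial S)=p\geq2g\geq2$. For every properly embedded planar surface in the Dehn filling $N(\alpha)$, there is a properly embedded planar surface in $N$ with the same oriented boundary.
\end{thm}

In Section~\ref{sectmono} we factor the monodromies of an infinite family of knots, so that all the exteriors come from one manifold $N$ by regluing a few subsurfaces of fibers. Theorem~\ref{transfer} shows that $N(\alpha)$ has no annuli along which the regluings could cancel. In Section~\ref{sectgeom} we deduce that the regluings cannot all give the same $Y$. Theorems~\ref{main} and~\ref{general} are proved in Section~\ref{sectproof}, and Section~\ref{sectques} lists some questions.


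\section{Finite surgeries and genus}\label{sectgenus}

The next statement could be read off from the classifications above. We give a short proof, whose definite-filling argument is Greene's~\cite{greenecabling}.

\begin{prop}\label{propgenus}
If $K\subset S^3$ is hyperbolic of genus $g$ and $S^3_{p/q}(K)$ is elliptic, then $K$ is fibered and $|p|\geq2g$.
\end{prop}

\begin{proof}
After mirroring, $p,q>0$. The manifold $Y=S^3_{p/q}(K)$ is an $L$-space, so the nonzero coefficients $a_j$ of $\Delta_K$ are $\pm1$ and alternate, with $a_g=1$~\cite{ozszlens}. Also $K$ is fibered~\cite{ghiggini,ni} and $p/q\geq2g-1$~\cite{ozszrational}. The condition on $\Delta_K$ excludes the figure-eight knot, so $g\geq2$. We need only rule out $q=1$, $p=2g-1\geq3$.

In that case the $Spin^c$ structures on $Y$ are indexed by $|i|\leq g-1$, and by~\cite[Theorem~1.2]{ozszrational},
\[d(Y,i)=\frac{(p-2|i|)^2}{4p}-\frac14-2t_i,\qquad t_i=\sum_{j\geq1}ja_{|i|+j}\geq1.\]
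In particular, $d(Y,g-1)<-2$.

Suppose $Y$ bounds a negative definite $4$-manifold $V$, and let $W$ be the trace of the surgery. By Donaldson's theorem~\cite{donaldson}, $V\cup-W$ has a $Spin^c$ structure $\mathfrak s$ with $c_1(\mathfrak s)^2+b_2=0$. If $\mathfrak s$ restricts to $i$ on $Y$, then~\cite[Theorem~9.6]{ozszabsolute} gives
\[4d(Y,i)\geq c_1(\mathfrak s|_V)^2+b_2(V)=c_1(\mathfrak s|_W)^2-1\geq\frac{(p-2|i|)^2}{p}-1,\]
contrary to $t_i\geq1$. So there is no such $V$, and in particular $Y$ is not a lens space.

Since $p$ is odd, $Y$ is tetrahedral or icosahedral. Hence $Y=\pm S^3_r(T_{2,3})$ with $r=6\pm3/k$ or $6\pm5/k$ for some $k\geq1$~\cite{moser}. Now $-S^3_r(T_{2,3})$ bounds a negative definite manifold for all $r>0$, and $S^3_r(T_{2,3})$ does for $r\geq4$~\cite{owensstrle}. As $p\geq3$, this leaves $S^3_3(T_{2,3})$ and $S^3_{7/2}(T_{2,3})$. Their least correction terms are $-3/2$ and $-19/14$, and neither is below $-2$.
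\end{proof}


\section{Planar surfaces in $N(\alpha)$}\label{sectplanar}

We find a Scharlemann cycle on $S$ and apply the usual tube-and-compress move~\cite{cgls}. Matignon and Sayari used Scharlemann cycles on a Seifert surface, with the same threshold $2g-1$, to bound reducing slopes~\cite{matignonsayari}. The count of ascents below is in the spirit of Duncan and Howie~\cite{duncanhowie}.

\begin{proof}[Proof of Theorem~\ref{transfer}]
Consider the planar surfaces $F\subset N(\alpha)$ with the given oriented boundary which are transverse to $S$ and meet the filling solid torus in meridian disks, each crossed exactly $p$ times by $\partial S$. Let $t$ be the number of these disks. Choose $F$ to minimize first $t$ and then the number of components of $F\cap S$. Suppose $t>0$.

No circle of $F\cap S$ bounds a disk in $S$. Otherwise we could compress $F$ along an innermost disk and discard any closed component.

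Label the meridian disks $1,\dots,t$ in the order in which $\partial S$ meets them. Since $F$ and $S$ are oriented, the two ends of an arc of $F\cap S$ lie on disks which the core of the filling crosses with opposite signs. In particular, they have different labels. So there are $e=pt/2$ arcs, and exactly $p$ of them have an end labeled $1$. The arcs cut $S$ into regions whose Euler characteristics sum to
\[e+1-2g>e-p.\]
Thus more than $e-p$ of the regions are disks.

The ends of the arcs cut $\partial S$ into \emph{corners}. A corner running from label $i$ to the next label has \emph{type} $i\in\{1,\dots,t\}$. As we follow the oriented boundary of a region, each side of an arc leads from one corner to another. Call that side an \emph{ascent} if the type strictly increases. Take an arc with labels $a<b$. One of its sides leads from type $b-1$ to type $a$, and is not an ascent. The other leads to type $b$, from type $a-1$ if $a>1$ and from type $t$ if $a=1$. It is an ascent exactly when $a>1$. So there are $e-p$ ascents in all.

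Some disk region $D$ therefore has no ascent, and so all its corners have the same type $i$. Its interior misses $F$. Its arcs join the disks $i$ and $i+1$ (mod $t$), so these disks have opposite signs and lie in the same component of $F$. Replace them by the annulus of $\partial_0N$ between them which contains the corners of $D$. This gives an oriented surface in which one component has genus one. The curve $\partial D$ crosses the new annulus always in the same direction, so it is nonseparating. Compressing along $D$ gives a planar surface with the same oriented boundary and $t-2$ meridian disks. This is a contradiction, so $t=0$.
\end{proof}


\section{The monodromies $\varphi_n$}\label{sectmono}

Let $S$ be an oriented surface of genus $g\geq1$ with one boundary component. Curves are always closed and homotopically nontrivial in their surface. Two curves \emph{cross} if they cannot be homotoped apart.

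A \emph{domain} is a compact, connected, $\pi_1$-injective subsurface $Z$ of the interior of $S$ which is not a disk or a pair of pants. It is \emph{proper} if it is not isotopic to $S$. Annuli parallel to $\partial S$ are allowed. Put $\xi(Z)=0$ for an annulus and $\xi(Z)=3g(Z)-3+|\partial Z|$ otherwise. Let $\Mod(Z)$ be the mapping class group relative to $\partial Z$. If $Z$ is not an annulus, $\CC(Z)$ is the graph of nonperipheral simple curves (the Farey graph when $\xi(Z)=1$), with metric $d_Z$. Two vertices at distance at least $3$ fill $Z$.

A sequence $f_n\in\Mod(Z)$ \emph{diverges} if $d_Z(x,f_nx)\to\infty$ for a fixed vertex $x$. For an annulus, it diverges if $f_n$ is the $k_n$-th power of the Dehn twist and $|k_n|\to\infty$.

Suppose $Z_1,\dots,Z_m$ are domains, $m\geq1$, and put $H_i=Z_i\times I$. Let $X$ be a compact, connected, oriented $3$-manifold whose boundary is identified with $\bigsqcup\partial H_i$. For $f=(f_i)\in\prod\Mod(Z_i)$, let $X[f]$ be the closed manifold formed by attaching each $H_i$, using $f_i$ on its top and the identity elsewhere. If $Z_i$ is an annulus, write $T_i=\partial H_i$. Otherwise, write $Z_i^+$ and $Z_i^-$ for the top and bottom of $H_i$. Let $\Sigma\subset\partial X$ be the union of all the $Z_i^\pm$. We call $X$ \emph{admissible} if it is irreducible and the following hold.
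\begin{enumerate}
\item[(A)] $\Sigma$ and the tori $T_i$ are incompressible.
\item[(B)] No properly embedded annulus joins a curve in $T_i$ to a curve in $\Sigma$, or to a curve in $T_j$ with $j\neq i$.
\item[(C)] There is no $I$-bundle in $X$ whose horizontal boundary is a $\pi_1$-injective subsurface of $\Sigma$ containing, up to isotopy, a whole component of $\Sigma$.
\end{enumerate}

The boundary of the mapping torus of an element of $\Mod(S)$ has the basis $\mu=\{\mathrm{pt}\}\times S^1$, $\lambda=\partial S$.

\begin{thm}\label{structure}
Fix a slope $\alpha=p\mu+q\lambda$ with $p\geq2g$. Let $\varphi_n\in\Mod(S)$ be pairwise nonconjugate pseudo-Anosov classes whose mapping tori satisfy $H^2(M_n;\Zed)=0$. Suppose each $\varphi_n$ moves some vertex of $\CC(S)$ a uniformly bounded distance. After passing to a subsequence, there are an admissible $X$ and a sequence $f_n=(f_{i,n})$, divergent in every coordinate, such that $X[f_n]$ is a connected summand of $M_n(\alpha)$.
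\end{thm}

\begin{proof}
We choose a shortest factorization of the $\varphi_n$, and show that an annulus violating (B) or (C) would shorten it.

\paragraph{1.} There are finitely many orbits of vertices in $\CC(S)$. So by Proposition~\ref{propfactor} below, after conjugating and passing to a subsequence,
\begin{equation}\label{eqnfactor}\varphi_n=\psi f_{m,n}\cdots f_{1,n},\qquad f_{i,n}\in\Mod(Z_i),\end{equation}
where $\psi$ and the proper domains $Z_i$ do not depend on $n$. Record the number of $Z_i$ with each value of $\xi$, from the largest value down. Among all subsequences, conjugates, and factorizations~\eqref{eqnfactor}, choose one for which this list is lexicographically least.

We have $m\geq1$, since the $\varphi_n$ are not conjugate. Each $f_{i,n}$ diverges. If not, then along a subsequence it is constant (for an annulus) or factors further by Proposition~\ref{propfactor}, and moving the constant factor to the left gives a smaller list.

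Extend the indices to $\Zed$ by $Z_{k+m}=\psi^{-1}(Z_k)$ and $f_{k+m,n}=\psi^{-1}f_{k,n}\psi$. Shifting the indices only conjugates $\varphi_n$.

\paragraph{2.} For $i\neq j$, say that $Z_i$ \emph{slides into} $Z_j$ if $Z_i$ can be isotoped into $Z_j$, and can be isotoped off each $Z_k$ with $k$ strictly between $i$ and $j$. We claim that this forces $Z_i$ to be an annulus and $j\equiv i\pmod m$.

Inverting $\varphi_n$ reverses the order of the domains, so we may assume $1=i<j$. Write $j=rm+s$ with $1\leq s\leq m$. Drop $n$ from the notation, and put $\varphi'=\psi f_m\cdots f_2$ and $u_l=\psi^lf_1\psi^{-l}$, so that $\varphi=\varphi'u_0$. The class $f_1$ commutes with $f_k$ for $1<k<j$. So for $0\leq l<r$, the class $u_l$ commutes with $f_2,\dots,f_m$, and $\varphi'u_l=u_{l+1}\varphi'$. Hence $\varphi$ is conjugate to $\varphi'u_r$. The class $u_r$ is supported in $Z_s$ and commutes with $f_2,\dots,f_{s-1}$. If $s\geq2$, then
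\[\varphi'u_r=\psi f_m\cdots(f_su_r)\cdots f_2\]
contradicts minimality. If $s=1$, then $\psi^r(Z_1)$ is isotopic into $Z_1$, and hence isotopic to $Z_1$. So $\varphi^r=\psi^rf_{rm}\cdots f_1$ preserves $Z_1$. As $\varphi$ is pseudo-Anosov and $Z_1$ is proper, $Z_1$ is an annulus parallel to $\partial S$. This proves the claim.

\paragraph{3.} Write the mapping torus of $\psi$ as the quotient of $S\times\R$ by $(x,t)\mapsto(\psi^{-1}x,t+m)$. Remove the interiors of the images of $H_k=Z_k\times[k-\frac14,k+\frac14]$, and call the result $N$. Reattaching the $H_i$ by the $f_{i,n}$ gives $M_n$, so
\[M_n(\alpha)=N(\alpha)[f_n].\]
Let $X$ be a prime summand of $N(\alpha)$ with nonempty boundary, and keep only the coordinates of $f_n$ that belong to $\partial X$. Then $X$ is irreducible and $X[f_n]$ is a summand of $M_n(\alpha)$. Any surface in $X$ can be isotoped off a ball, and so regarded as a surface in $N(\alpha)$. The fiber $S\times\{\frac12\}$ lies in $N$, so Theorem~\ref{transfer} applies.

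No curve in $\Sigma$ bounds a disk in $N$, because fibers are $\pi_1$-injective. A curve in $T_i$ bounding a disk in $N$ would have to be the meridian of the solid torus $H_i$. Then some sphere in $S\times\R$ would meet the core of $H_i$ once, although $H_2(S\times\R)=0$. By Theorem~\ref{transfer}, (A) holds. Moreover, an annulus in $X$ joining curves in $\Sigma\cup\bigcup T_i$ can be replaced by an annulus in $N$ with the same oriented boundary, since the replacement cannot be two disks.

We will lift these annuli to $S\times\R$ and use the following fact.
\begin{quote}
$(\dagger)$ Let $A\subset S\times\R$ be an annulus whose core is homotopic to a nonzero power of a simple curve $\gamma$. If its ends lie on opposite sides of $S\times\{k\}$ and it misses $Z_k\times\{k\}$, then $\gamma$ can be isotoped off $Z_k$.
\end{quote}
To see this, lift $A$ to $S_\gamma\times\R$, where $S_\gamma$ is the annular cover of $S$ associated with $\gamma$. The lift meets level $k$ in a cycle which is nonzero in $H_1(S_\gamma)$. If $\gamma$ crossed a simple curve of $Z_k$, peripheral or not, that curve would have a lift joining the two ends of $S_\gamma$, and this lift would meet the cycle. So $\gamma$ crosses no such curve, which gives $(\dagger)$.

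\paragraph{4.} Suppose (B) fails. We get an annulus in $S\times\R$ from $\partial H_i$ to $\partial H_j$ which misses the interiors of all the $H_k$. Here $Z_i$ is an annulus and $j\not\equiv i\pmod m$. If its core is null-homotopic, both ends are meridians of solid tori, and again some sphere meets the core of $H_i$ once. Otherwise its core is homotopic to a nonzero power of the core of $Z_i$. This power is homotopic into $Z_j$, so $Z_i$ is isotopic into $Z_j$. By $(\dagger)$, $Z_i$ slides into $Z_j$, contrary to Step~2.

\paragraph{5.} Suppose (C) fails for a connected $I$-bundle $J$. By symmetry, assume that $Z_i^+$ is a component of its horizontal boundary.

First let $J$ be a product. Its other end lies in a different component of $\Sigma$. For each vertex $\gamma$ of $\CC(Z_i)$, replace $\gamma\times I\subset J$ by an annulus in $N$, and lift it so that it starts on the top of $H_i$. It ends on a nonperipheral curve in the top or bottom of some $H_{j(\gamma)}$. By $(\dagger)$ with $k=i$, we have $j(\gamma)>i$. Let $j$ be the least of the $j(\gamma)$. The vertices of $\CC(Z_i)$ fill $Z_i$, so $(\dagger)$ shows that $Z_i$ can be isotoped off $Z_k$ for $i<k<j$. Each $\gamma$ can be isotoped either into $Z_j$ or off $Z_j$, so none crosses $\partial Z_j$. Hence $Z_i$ itself can be isotoped into or off $Z_j$. Some $\gamma$ is nonperipheral in $Z_j$, so the first alternative holds. Thus $Z_i$ slides into $Z_j$, contrary to Step~2.

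Now let $J$ be twisted. Its vertical boundary annuli pair off the components of $\partial Z_i^+$. With the boundary orientation, the curves $c,c'$ of a pair form the oriented boundary of an annulus in $X$, and therefore of an annulus in $N\subset M_n$. Since $H^2(M_n;\Zed)=0$, we can trivialize the plane field tangent to the fibers of $M_n$. Every oriented simple curve in a fiber then has a winding number $w$. Two such curves which are homotopic in $M_n$ are isotopic through curves in fibers, as one sees by lifting to $S\times\R$. Hence $w(c')=-w(c)$ for each pair. But by the Poincar\'e--Hopf theorem, the winding numbers of the components of $\partial Z_i^+$ sum to $\chi(Z_i)\neq0$. This contradiction proves (C).
\end{proof}

The remaining proposition is a crude form of the Masur--Minsky hierarchy construction~\cite{masurminsky}.

\begin{prop}\label{propfactor}
Let $Z$ be a nonannular domain, and let $f_n\in\Mod(Z)$ with $d_Z(x,f_nx)$ bounded. Along a subsequence, $f_n=hf_{r,n}\cdots f_{1,n}$, where $h$ is fixed and each $f_{l,n}$ is supported in a fixed domain of smaller $\xi$.
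\end{prop}

\begin{proof}
The connected graph $\CC(Z)$ has finitely many orbits of vertices and edges. Choose a set $V\ni x$ of orbit representatives for the vertices. There is a finite set $\Omega\subset\Mod(Z)$ such that every neighbor of $v\in V$ has the form $s\omega v'$, where $s$ fixes $v$, $\omega\in\Omega$, and $v'\in V$. By induction on $d=d_Z(x,f_nx)$,
\[f_n=s_1\omega_1\cdots s_d\omega_ds_{d+1},\]
where each $s_l$ fixes a vertex in $V$. The stabilizer of $v$ has a subgroup of finite index consisting of products of classes supported on the components of $Z$ cut along $v$. A class supported on a pair of pants is a product of three classes supported on annuli. Pass to a subsequence on which all the finite choices agree, and move the constant factors to the left by conjugating the others.
\end{proof}


\section{The geometry of $X[f_n]$}\label{sectgeom}

If a slope $s$ has length $\ell(s)$ on a cusp torus of area $A$, its \emph{normalized length} is $L(s)=\ell(s)/\sqrt A$. We have
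\begin{equation}\label{eqnlengths}L(s)L(s')\geq\Delta(s,s').\end{equation}
On the maximal neighborhood of a single cusp, every slope has length at least $1$, so $A\geq\sqrt3/2$.

Recall that $(E,P_E)$ is \emph{pared} if $E$ is irreducible, $P_E\subset\partial E$ is a union of incompressible annuli and tori, and every $\pi_1$-injective singular torus, or singular annulus with boundary in $P_E$, is homotopic rel boundary into $P_E$. Suppose also that $\partial E-P_E$ is incompressible. Thurston's \emph{window} is then an $I$-bundle in $E$, made from the $I$-bundles and the thickened frontier annuli of the characteristic submanifold. Its horizontal boundary $\Phi$ is a $\pi_1$-injective subsurface of $\partial E-P_E$. Each end of an essential singular annulus in $(E,\partial E-P_E)$ is homotopic in $\partial E-P_E$ into $\Phi$.

We use three results on hyperbolic $3$-manifolds.
\begin{enumerate}
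\item[(H1)] \emph{Uniform filling}~\cite{hk,fps}. Given $k$ and $\epsilon>0$, there is $L_0$ with the following property. If at most $k$ cusps of any finite-volume hyperbolic $3$-manifold are filled along slopes with $L\geq L_0$, then the result is hyperbolic and the cores are geodesics shorter than $\epsilon$.
\item[(H2)] \emph{Only windows break}~\cite[Theorem~0.1]{thurstoniii}, \cite[Theorem~2.7]{bbcm}. Consider the discrete faithful representations $\pi_1E\to PSL_2(\mathbb C)$ in which $P_E$ is parabolic. Their restrictions to any component of the complement of the window are bounded up to conjugacy.\footnote{This is the first assertion of Thurston's theorem. The second assertion, which Ohshika showed to be false~\cite{ohshika}, is not used.}
\item[(H3)] \emph{Quasiconvexity}~\cite[Section~3]{minskybounded}, \cite[Section~6]{minskymodels}. Given a nonannular domain $Z$ and a sufficiently large $D$, there is $D_1$ with the following property. For every discrete faithful representation $\pi_1Z\to PSL_2(\mathbb C)$ with $\partial Z$ parabolic, the curves of length at most $D$ form a $D_1$-quasiconvex subset of $\CC(Z)$.
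\end{enumerate}

\begin{thm}\label{regluing}
Let $X$ be admissible and let $f_n$ diverge in every coordinate. Then the manifolds $X[f_n]$ are not all homeomorphic to one manifold $Y$ with no incompressible torus.
\end{thm}

Gluings by maps of large distance were studied, using (H2), by Brock, Minsky, Namazi, and Souto~\cite{bmns}. The idea of bounding cusp area from below by counting short arcs, used in Step~4, is due to Futer and Schleimer~\cite{futerschleimer}.

\begin{proof}
Suppose they are. We pass to subsequences freely.

\paragraph{1.} Form $Q_n$ from $X$ by gluing each $Z_i^-$ to $Z_i^+$ by $f_{i,n}$. We write $Z_i$ for the resulting surface in $Q_n$. The boundary of $Q_n$ consists of the tori $T_i$, together with a torus $T_c$ for each boundary curve $c$ of a nonannular $Z_i$. On any torus that meets $\Sigma$ in peripheral curves, call the slope of those curves \emph{level}. The manifold $Y$ is a Dehn filling of $Q_n$. On $T_c$ the filling slope is not level. On $T_i$ it has the form $\mu_i+k_{i,n}\lambda_i$ with $|k_{i,n}|\to\infty$, so we may assume that these slopes are distinct and converge to $\lambda_i$.

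Let $P$ be the closure of $\partial X-\Sigma$. The JSJ decomposition of the pair $(X,P)$~\cite{jacoshalen,johannson} cuts $X$, along incompressible tori and annuli with boundary in $P$, into Seifert fibered pieces and pared manifolds. Let $E$ be the union of the pieces which are not Seifert fibered, pushed slightly away from $P$ and from the cutting surfaces. Let $P_E$ be its frontier. Then $(E,P_E)$ is pared, and $\partial E-P_E$ is $\Sigma$ minus a collar of $\partial\Sigma$. We may take the $f_{i,n}$ to be the identity on this collar.

The image $E_n$ of $E$ in $Q_n$ is bounded by tori. The closure $G$ of its complement does not depend on $n$. It is a union of Seifert fibered pieces and collars along incompressible tori and fibered annuli, so it is an irreducible graph manifold. No component of $G$ is a solid torus: a component meeting $\partial Q_n$ has a second boundary torus unless it is all of $X$, and the other components are bounded by incompressible tori of $X$. By (B), $Q_n\neq T^2\times I$.

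Collapse the components of $G$ homeomorphic to $T^2\times I$, and cut the others along their JSJ tori. By the \emph{pieces} of $Q_n$ we mean the resulting Seifert pieces, each with a fixed fibration, and the components of $E_n$. No Seifert piece is a solid torus or $T^2\times I$, and adjacent Seifert pieces have different fibers.

Each annulus of $G\cap\Sigma$ joins some $T_c$ to a torus of $\partial E_n$. Unless it has been collapsed, it is isotopic to a vertical annulus in a Seifert piece. Call such a piece \emph{anchored}. An anchored piece borders $E_n$ along a torus which meets $\Sigma$, and its fiber is the level slope there. An unanchored Seifert piece has no boundary torus meeting $\Sigma$. It contains at most one of the $T_i$: a vertical annulus joining two of them would violate (B), after we cut it at its first essential intersection with $\Sigma$, if there is one.

\paragraph{2.} Fix a nonannular $Z=Z_i$. By (C), neither side $Z^\pm$ lies entirely in the window of $(E,P_E)$. So each side contains a nonperipheral simple curve disjoint from $\Phi$. In $Z\subset Q_n$, these two fixed curves become vertices $\gamma^+$ and $\gamma^-_n$ of $\CC(Z)$, and divergence gives
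\[d_Z(\gamma^+,\gamma_n^-)\to\infty.\]
An end of an essential singular annulus in $(E,\Sigma)$ does not cross $\gamma^+$ if it lies on $Z^+$, and does not cross $\gamma^-_n$ if it lies on $Z^-$.

\paragraph{3.} The components of $E_n$ are hyperbolic for large $n$. To see this, take a $\pi_1$-injective singular torus in $E_n$, and minimize the number of circles in the preimage of $\Sigma$. If there are none, the torus is peripheral, since $E$ is pared. Otherwise the circles cut it into essential annuli in $(E,\Sigma)$. Each circle, lying in some $Z$, crosses neither $\gamma^+$ nor $\gamma_n^-$. These two curves fill $Z$, so the circle is peripheral in $Z$. Since $E$ is pared, all the annuli can be homotoped into $P_E$, and the torus is again peripheral. Each component of $E_n$ is Haken and its fundamental group is not virtually abelian, so Thurston's hyperbolization theorem applies~\cite{thurston3d}.

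By (H2), the lengths of $\gamma^+$ and $\gamma_n^-$ in $E_n$ are bounded independently of $n$.

\paragraph{4.} We claim that \emph{on a torus $T\subset\partial E_n$ which meets $\Sigma$, any sequence of nonlevel slopes has $L\to\infty$.}

Let $c\subset T$ be a boundary curve of $Z\cap E_n$. By Proposition~\ref{propcusp}(a) below, $c$ has bounded length on the maximal cusp at $T$. By~\eqref{eqnlengths}, it is enough to show that the area of this cusp tends to infinity.

Let $\Gamma$ be the fundamental group of this component of $E_n$, and let $\Pi=\pi_1Z\subset\Gamma$. Suppose a nontrivial element $w$ lies in $\Pi\cap h\Pi h^{-1}$ with $h\in\Gamma-\Pi$. In the Bass--Serre tree of the splitting along $\Sigma$, the element $w$ fixes the edge corresponding to $\Pi$ and some other edge, and hence an adjacent edge. So $w$ is an end of an essential singular annulus in $(E,\Sigma)$, and by Step~2,
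\begin{equation}\label{eqnmiss}w\text{ fails to cross at least one of }\gamma^+,\ \gamma_n^-.\end{equation}
In particular, a vertex of $\CC(Z)$ which is parabolic in $\Gamma$ lies within distance $1$ of $\gamma^+$ or $\gamma^-_n$, since it commutes with an element outside $\Pi$.

By Step~3 and (H3), every vertex of a geodesic from $\gamma^+$ to $\gamma^-_n$ is a bounded distance from a curve of bounded length. Choose vertices of this geodesic which are far from each other and from its ends, and apply Proposition~\ref{propcusp}(b) to the nearby curves. We obtain $\nu_n\to\infty$ arcs $a$ from $c$ to $c$, and curves $\delta_a$ disjoint from them, with these properties:
\begin{itemize}
\item the curves $\delta_a$ are so far apart that the arcs are pairwise nonhomotopic;
\item each $\delta_a$ has distance at least $3$ from both $\gamma^+$ and $\gamma_n^-$;
\item a lift of $a$ joins two horoballs $B_1,B_2$ of the maximal cusp whose distance is at most a constant $r$ independent of $n$.
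\end{itemize}

Different arcs give different $\Gamma$-orbits of pairs $(B_1,B_2)$. Indeed, suppose $h\in\Gamma$ carries the pair for $a'$ to the pair for $a$. Let $u_1,u_2\in\Pi$ be the conjugates of $c$ at the two ends of $a$, and define $u_1',u_2'$ likewise. The stabilizer of a horoball contains only one $\Gamma$-conjugate of $c$, so $hu_k'h^{-1}=u_k$. If $h\in\Pi$, the arcs are homotopic. If not, \eqref{eqnmiss} applies to a nonperipheral element $w$ of the nonabelian group $\langle u_1,u_2\rangle$. But $w$ is carried by $a\cup c$, so it does not cross $\delta_a$ either. This is impossible, since $\delta_a$ fills $Z$ together with either $\gamma^+$ or $\gamma_n^-$.

Now place $B_1$ at height $1$ about $\infty$ in the upper half-space. We have $\nu_n$ horoballs of Euclidean diameter at least $e^{-r}$, inequivalent under the stabilizer of $\infty$. They and their translates have disjoint interiors, so their base points are at least $e^{-r}$ apart. The cusp therefore has area at least $\nu_n\pi e^{-2r}/4$. This proves the claim.

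\paragraph{5.} Let $T\subset\partial E_n$ be a torus disjoint from $\Sigma$, so that $T$ is a component of $P_E$. We claim that \emph{if distinct slopes $s_n$ on $T$ converge to a slope $\sigma$, and no annulus in $E$ joins $\sigma$ to $\Sigma$, then $L(s_n)\to\infty$.}

Suppose first that an embedded annulus in $E$ joins some slope $\tau$ on $T$ to a curve in $Z^\pm$. That curve is parabolic. Proposition~\ref{propcusp}(a), applied to a component of $Z$ cut along it, bounds $L(\tau)$. Since $\tau\neq\sigma$, we have $\Delta(s_n,\tau)\to\infty$, and~\eqref{eqnlengths} gives the claim.

If there is no such annulus, then the component of the complement of the window which contains $T$ is not $T^2\times I$, so its fundamental group is nonelementary. By (H2), the representations of this group are bounded up to conjugacy. Their limits are discrete and faithful, by the theorem of Chuckrow and J{\o}rgensen~\cite{jorgensen}. So the marked cusp shapes of $T$ stay in a compact set, and distinct slopes have $L\to\infty$.

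\paragraph{6.} We now delete Seifert pieces one at a time. At each stage we have a connected union $U$ of pieces which contains $E_n$, and $Y$ is the filling of $U$ along slopes $s_n(T)$, one for each torus $T\subset\partial U$. We maintain two conditions.
\begin{enumerate}
\item[(i)] If $T$ bounds a hyperbolic piece of $U$, then $L(s_n(T))\to\infty$.
\item[(ii)] If $T$ bounds a Seifert piece of $U$, then either $T\subset\partial Q_n$ and it has its original filling slopes, or the $s_n(T)$ are distinct and converge to a slope other than the fiber.
\end{enumerate}
These hold for $U=Q_n$, by Steps~4 and~5 and (B).

For a piece $R$ of $U$, let $R_n$ be its filling along the tori that it shares with $\partial U$. For large $n$, it is hyperbolic by (H1) if $R$ is hyperbolic, and it is Seifert fibered if $R$ is. Suppose a decomposing torus remains in the interior of $U$. That torus compresses in $Y$, so some $R_n$ has compressible boundary and is a solid torus. We may take $R$ independent of $n$. Delete $R$ from $U$, and let $s_n(T)$ be the meridian of $R_n$ on $T=\partial R_n$. We check (i) and (ii) for $T$.

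If $R$ is anchored, then $T$ must be the torus of $\partial E_n$ described in Step~1. The meridian of a fibered solid torus is not the fiber, so $s_n(T)$ is not level, and Step~4 gives (i).

Suppose $R$ is unanchored, with fiber $\theta$. The base of $R_n$ is a disk with at most one cone point, while $R$ is neither a solid torus nor $T^2\times I$. So some filling slope of $R$ is at distance $1$ from $\theta$. Distinct slopes converging to a slope other than $\theta$ have distance from $\theta$ tending to infinity. Hence this filling is on a torus $T_i$ with $\lambda_i=\theta$, and by Step~1 it is the only torus of $\partial Q_n$ in $R$. Use a section to write slopes on $\partial R$ as rational numbers, with $\theta=\infty$. Up to sign and an additive constant, $s_n(T)$ is the sum of the filling slopes. The term from $T_i$ tends to infinity and the others converge. Thus we may assume that the $s_n(T)$ are distinct and converge to $\theta$.

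If the piece across $T$ is Seifert fibered, its fiber is not $\theta$, and (ii) holds. If it is hyperbolic, no annulus in $E$ joins $\theta\subset T$ to $\Sigma$, since adding a vertical annulus from $T$ to $T_i$ would violate (B). So Step~5 gives (i).

\paragraph{7.} Eventually $U$ is a single piece $R$, and $Y=R_n$. If $R$ is hyperbolic, then by (i) and (H1) the manifold $Y$ is hyperbolic with arbitrarily short closed geodesics. This contradicts Mostow rigidity.

Otherwise $E_n$ is empty and $R$ is an unanchored Seifert piece. A closed orientable $3$-manifold has finitely many Seifert fibrations up to isomorphism, apart from those over $S^2$ with at most two cone points~\cite{orlik}. For the latter, the Euler number is zero or at most $|H_1|$ in absolute value. So the Euler numbers of the $R_n$ are bounded. By (ii) and Step~1, at most one sequence of filling slopes converges to the fiber. If one did, the Euler numbers would be unbounded, so none does. The cores of all the fillings therefore have multiplicities tending to infinity. This gives infinitely many fibrations of $Y$, so for large $n$ the base is $S^2$ with at most two cone points. Then $R$ is a solid torus or $T^2\times I$, which is a contradiction.
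\end{proof}

\begin{prop}\label{propcusp}
Let $Z$ be a compact, connected, orientable surface with $\chi(Z)<0$, mapped $\pi_1$-injectively to a finite-volume orientable hyperbolic $3$-manifold so that $\partial Z$ is parabolic. Let $c$ be a component of $\partial Z$, let $C$ be the maximal neighborhood of the corresponding cusp, and put $\Lambda=2\sinh(\pi|\chi(Z)|)$.
\begin{enumerate}
\item[(a)] The length of $c$ on $\partial C$ is at most $\Lambda$.
\item[(b)] Suppose $\delta\in\CC(Z)$ is not parabolic and has length at most $D$. Then there is an essential simple arc $a$ from $c$ to $c$ whose lifts join distinct horoballs of $C$ at distance at most $2\log\Lambda$. There is also a vertex $\delta_a$ disjoint from $a$, with $d_Z(\delta,\delta_a)$ bounded in terms of $Z$ and $D$.
\end{enumerate}
\end{prop}

\begin{proof}
Represent $Z$ by a pleated surface, realizing $\delta$ in case (b)~\cite{ceg}. This gives a finite-area hyperbolic metric on the interior of $Z$ for which the map is $1$-Lipschitz and $\delta$ has length at most $D$. Expand the cusp neighborhood at $c$ in this metric until it touches itself at a point $y$. The length of its boundary equals its area, which is at most $2\pi|\chi(Z)|$. Let $a$ be the geodesic arc running from the cusp to itself through $y$.

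The conjugates $u_1,u_2$ of $c$ at the ends of a lift of $a$ move the lift of $y$ by at most $2\pi|\chi(Z)|$. The same is true of its image $y'\in\mathbb H^3$. They do not commute, so they preserve distinct horoballs $B_1,B_2$ covering $C$. Let $\ell\geq1$ be the length of $c$ on $\partial C$, and let $r_k$ be the signed distance from $\partial B_k$ to $y'$, positive outside $B_k$. Then
\[\ell e^{r_k}=2\sinh\big(\tfrac12d(y',u_ky')\big)\leq\Lambda.\]
At least one $r_k$ is nonnegative, which gives (a). Both are at most $\log\Lambda$, which bounds $d(B_1,B_2)$.

The point $y$ divides the horocycle into two loops. They are homotopic to the boundary curves, other than $c$, of a regular neighborhood of $a\cup c$. In case (b), $Z$ is not a pair of pants, so one of them is nonperipheral. Call it $\delta_a$. Both $\delta$ and $\delta_a$ have bounded length. The collar lemma bounds their intersection number, and hence their distance.
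\end{proof}


\section{Proof}\label{sectproof}

\begin{proof}[Proof of Theorem~\ref{general}]
Suppose there are infinitely many pairwise nonhomeomorphic pairs $(M_n,\alpha_n)$. We may take $p=|H_1(Y)|$. The genera are at most $p/2$, so we may assume that each $M_n$ is the mapping torus of a pseudo-Anosov class $\varphi_n\in\Mod(S)$ for one surface $S$, and that $\alpha_n=p\mu+q_n\lambda$. Composing $\varphi_n$ with a boundary twist preserves $M_n$ and changes $q_n$ by $\pm p$. So we may also assume that $q_n=q$ is constant. The $\varphi_n$ are then pairwise nonconjugate. Each $M_n$ is a knot exterior in a homology sphere, so $H^2(M_n;\Zed)=0$.

By Proposition~\ref{propcusp}(a), the length of $\lambda$ on the maximal cusp of $M_n$ is bounded. If the cusp areas were unbounded, then $L(\alpha_n)$ would be unbounded by~\eqref{eqnlengths}. By (H1), $Y$ would be hyperbolic with arbitrarily short geodesics. So the areas are bounded.

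Futer and Schleimer proved that this area is at least $1/(450\chi(S)^4)$ times the stable translation distance of $\varphi_n$ in the arc complex~\cite{futerschleimer}. Sending an arc to a curve disjoint from it is coarsely Lipschitz and coarsely equivariant, so the stable translation distances in $\CC(S)$ are bounded as well. Since $\CC(S)$ is Gromov hyperbolic~\cite{masurminsky}, each $\varphi_n$ moves some vertex a uniformly bounded distance.

Theorem~\ref{structure} now gives an admissible $X$ and divergent $f_n$ such that each $X[f_n]$ is a connected summand of $Y$. There are finitely many summands of $Y$ up to homeomorphism, and none contains an incompressible torus. Along a subsequence, this contradicts Theorem~\ref{regluing}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $p$. A nontrivial knot with a finite $p/q$-surgery satisfies $|p/q|\geq2g(K)-1$~\cite{ozszlens,ozszrational}, which bounds both $q$ and $g(K)$. If it is not hyperbolic, it is a torus knot or a cable of a torus knot~\cite{bleilerhodgson,boyerzhang,wu}, and there are finitely many of these in each genus.

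Suppose $K$ is hyperbolic. There are finitely many lens spaces of order $|p|$, and by Doig's theorem~\cite[Theorem~1]{doig} (see also~\cite{nizhang}), finitely many other elliptic manifolds arise as $p/q$-surgery on a knot. None of them contains an incompressible torus. By Proposition~\ref{propgenus} and Theorem~\ref{general}, each comes from finitely many knot exteriors. An exterior determines the knot up to mirroring~\cite{gordonluecke}. This proves the first statement.

Now fix the genus $g$, and let $K$ be hyperbolic with a finite $p/q$-surgery. Proposition~\ref{propcusp}(a) bounds $L(\lambda)$ in terms of $g$, and (H1) bounds $L(p/q)$. By~\eqref{eqnlengths}, $|p|$ is bounded in terms of $g$. So the second statement follows from the first.
\end{proof}


\section{Questions}\label{sectques}

Can Theorem~\ref{main} be made effective? A computable bound on the dilatation of $K$ in terms of $p$ would reduce the Berge conjecture for any one lens space to a finite check.

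Does Theorem~\ref{general} hold when $Y$ contains an incompressible torus? In the proof of Theorem~\ref{regluing}, that hypothesis enters only in Step~6.

What happens when $|p|=2g-1$? This is the only $L$-space slope that Theorem~\ref{general} misses. Theorem~\ref{transfer} fails there: a curve pushed off the fiber of the trefoil can bound a disk in $S^3$ without bounding one in the knot exterior.

Are there finitely many $L$-space knots of each genus? By Theorem~\ref{general}, infinitely many hyperbolic ones of the same genus would give, for every large $p$, infinitely many hyperbolic $L$-spaces with $|H_1|=p$ that are knot surgeries.


\end{document}
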